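\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\titre}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\Even}{\mathrm{Even}}
\newcommand{\Seg}{\mathrm{Seg}}
\newcommand{\Paths}{\mathrm{Paths}}

\title[Rewiring maps]{Rewiring maps, or a bijective route to the formulas
of Jackson--Visentin and Goulden--Jackson.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
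A map is \emph{even} if all its faces have even degree. Jackson and Visentin
proved algebraically that even maps of genus $g$ are as numerous as bipartite
maps of genus $h\leq g$ decorated with $2h$ bits and $2g-2h$ white vertices.
Their quadrangulation conjecture asks for a bijection. We give one for maps
with labelled half-edges, in every genus and for all face degrees. It runs in
polynomial time and satisfies a refinement conjectured by La Croix.

The same construction proves the KP equation for maps bijectively, and with it
the recurrences of Goulden--Jackson and Carrell--Chapuy in every genus.
Bijections between unlabelled rooted maps follow by a cancellation procedure,
for which we claim no polynomial time bound.
\end{abstract}

\maketitle

\section{Introduction.}\label{sec:intro}

All maps in this paper are drawn on closed orientable surfaces. A map is
\emph{even} if each of its faces has even degree. Even maps on the sphere are
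bipartite, but this fails in positive genus. A \emph{decorated map} is a
triple $(B,T,b)$, where $B$ is a bipartite map of some genus $h$ with a white
root-vertex, $T$ is a set of white vertices of even cardinality, and
$b\in\{0,1\}^{2h}$. Its \emph{total genus} is $h+|T|/2$.

We construct a bijection $\Phi$ from even maps of genus $g$ to decorated maps
of total genus $g$. It preserves the face degrees and sends a bipartite map $B$
to $(B,\emptyset,0)$. Let $E_g(\mu)$ be the number of rooted even maps of genus
$g$ with multiset of face degrees $\mu$, let $\cB_g(\mu)$ be the set of the
bipartite ones, and let $w(B)$ be the number of white vertices of $B$. Then
$\Phi$ proves
\begin{equation}\label{eq:JV}
E_g(\mu)=\sum_{h=0}^g4^h\sum_{B\in\cB_h(\mu)}\binom{w(B)}{2g-2h}.
\end{equation}
Jackson and Visentin obtained this formula from characters of the symmetric
group, first for quadrangulations \cite{JV1} and then in general \cite{JV2}.
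Fang extended it to constellations \cite{Fang}. Bipartite quadrangulations
encode general maps by Tutte's construction \cite{Tutte}, and the
\emph{quadrangulation conjecture} \cite{JV1,Atlas} asks for a natural bijection
which explains \eqref{eq:JV} and extends that construction. The furthest
bijective result we know of is due to Bettinelli and Korkotashvili \cite{BK}.
They treat one-face maps on the torus, together with a variant for covered maps.
They leave open general maps of genus one, and one-face maps of higher genus.

La Croix \cite{LaCroix} conjectured that the bijection for quadrangulations can
be chosen so that, in our dual language, the root-edge is a loop exactly when
the root-vertex of the image is in $T$. The bijection $\Phi$ has this property
for all face degrees. Hence the number of maps counted by $E_g(\mu)$ whose
root-edge is not a loop is
\begin{equation}\label{eq:LC}
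E'_g(\mu)=\sum_{h=0}^g4^h\sum_{B\in\cB_h(\mu)}\binom{w(B)-1}{2g-2h}.
\end{equation}
We know of no earlier proof of this identity.

A second bijection $\Theta$ is built from the same moves. Let
$m_g(\la_1,\ldots,\la_k)$ be the series of maps of genus $g$ with $k$ distinct
rooted faces of degrees $\la_1,\ldots,\la_k$, counted by edges, vertices and
degrees of the other faces. The bijection $\Theta$ proves the \emph{KP equation}
\begin{equation}\label{eq:KP}
4\,m_g(1,3)=3\,m_g(2,2)+m_{g-1}(1,1,1,1)
+6\sum_{g_1+g_2=g}m_{g_1}(1,1)\,m_{g_2}(1,1).
\end{equation}
Let $t_g(n)$ count rooted triangulations of genus $g$ with $3n$ edges, and let
$q_g(n)$ count rooted maps of genus $g$ with $n$ edges. Set $t_0(0)=q_0(0)=1$,
and let all other values with $n\leq 0$ or $g<0$ be zero. For $n\geq1$, local
operations turn \eqref{eq:KP} and its bipartite version into the recurrence of
Goulden and Jackson \cite{GJ},
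\begin{equation}\label{eq:GJ}
\begin{split}
(n+1)t_g(n)={}&4(3n-1)t_g(n-1)+4n(3n-2)(3n-4)t_{g-1}(n-2)\\
&+4\sum(3i+2)(3j+2)t_{g_1}(i)t_{g_2}(j)+2\cdot\mathbf 1_{n=g=1},
\end{split}
\end{equation}
and that of Carrell and Chapuy \cite{CC},
\begin{equation}\label{eq:CC}
\begin{split}
(n+1)q_g(n)={}&4(2n-1)q_g(n-1)+(n-1)(2n-1)(2n-3)q_{g-1}(n-2)\\
&+3\sum(2i+1)(2j+1)q_{g_1}(i)q_{g_2}(j).
\end{split}
\end{equation}
Both sums are over $i+j=n-2$ and $g_1+g_2=g$. The original proofs go through
Schur functions. Louf \cite{Louf} gave bijections for the planar case. Chapuy,
F\'eray and Fusy \cite{CFF} explained the one-face case of the refinement of
\eqref{eq:CC} by faces, which is the Harer--Zagier recurrence. We know of no
earlier bijective proof of \eqref{eq:GJ} or \eqref{eq:CC} in arbitrary genus.

Let us state the limits of these results. The bijections $\Phi$ and $\Theta$
act on maps with labelled half-edges, and $\Theta$ relates $2^g$ copies of each
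side of \eqref{eq:KP}. They involve no signs and run in polynomial time, but
they do not commute with relabelling. We deduce deterministic bijections
between unlabelled rooted maps by the cancellation procedure of Feldman and
Propp \cite{FP}, which may be slow. If ``natural'' is taken to mean a direct
surgery on unlabelled maps, then that stronger form of the problems remains
open.

Our approach has a parallel in the work of Bernardi and Chapuy on covered maps
\cite{BC}. They describe a map with a marked submap by its \emph{motion
function}. They then \emph{unfold} it into two independent objects, and so
trade a shuffle of two maps for a pair. We use their terminology, although
we do not apply their bijection itself. We follow the motion function while the
edges are deleted one at a time, and unfold the resulting history into a
\emph{skeleton} and an independent \emph{wiring}. Each of our identities, one
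of which involves shuffles of two maps, is then proved by changing the wiring
alone. Edge deletion in positive genus goes back to Walsh and Lehman
\cite{WL}. Our histories are analogues of the monodromy graphs of \cite{CJM},
and are related to the pants decompositions of \cite{BGM}. The moves on wirings
are a bijective form of the Virasoro commutation relations.

Section~\ref{sec:defs} fixes the notation, and Section~\ref{sec:diagrams}
encodes maps by diagrams. Section~\ref{sec:bij} describes the two bijections,
and Section~\ref{sec:enum} derives the formulas above. The proofs of
bijectivity are in Section~\ref{sec:proofs}. Section~\ref{sec:rooted} removes
the labels and explains the algebraic origin of the moves.

\section{Definitions}\label{sec:defs}

We write $[k]=\{1,\ldots,k\}$, and $kX$ for the disjoint union of $k$ copies of
a set $X$.

\titre{Maps.} A \emph{labelled pseudo map} of size $n\geq1$ is a permutation
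$\phi$ of the set $[2n]$ of \emph{half-edges}. We put
$\al=(1,2)(3,4)\cdots(2n-1,2n)$ and $\si=\phi\al$. The \emph{faces},
\emph{edges} and \emph{vertices} are the cycles of $\phi$, $\al$ and $\si$. The
\emph{components} are the orbits of $\langle\phi,\al\rangle$. A \emph{labelled
map} is a labelled pseudo map with one component. If it has $v$ vertices and $f$
faces, its \emph{genus} $g$ is given by $v-n+f=2-2g$.

The \emph{root} is the half-edge $2n$. A \emph{relabelling} is a conjugation by
a permutation commuting with $\al$. The $2^{n-1}(n-1)!$ relabellings which fix
the root act freely on labelled maps, and their orbits are the \emph{rooted
maps}. A pseudo map is \emph{bicolored} if it comes with a proper coloring of
its vertices in black and white. A half-edge has the color of its vertex.

\titre{Marks and shuffles.} Let $\la=(\la_1,\ldots,\la_k)$ be a list of
positive integers. A pseudo map is \emph{$\la$-marked} if it comes with a list
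of $k$ half-edges lying in distinct faces, of degrees $\la_1,\ldots,\la_k$. Let
$\cM_g(\la)$ be the set of $\la$-marked labelled maps of genus $g$. Let $\cS_g$
be the set of $(1,1,1,1)$-marked labelled pseudo maps with two components whose
genera add up to $g$, one containing the first two marks and the other the last
two. Such an object is a \emph{shuffle} of two $(1,1)$-marked maps. The
$2^nn!$ relabellings act freely on the elements of size $n$ of all these sets.

In the \emph{bicolored version} of these definitions, the pseudo maps are
bicolored, the marked half-edges are black, and the marked faces have degrees
$2\la_1,\ldots,2\la_k$.

\titre{Motion functions.} Let $S_i=\{2i+1,\ldots,2n\}$ be the submap left after
deleting the first $i$ edges. Its \emph{motion function} \cite{BC} is the
permutation $\theta_i$ which agrees with $\phi$ on $S_i$ and with $\si$
elsewhere. Thus
\[
\theta_0=\phi,\qquad \theta_i=\theta_{i-1}\circ(2i-1,2i),\qquad\theta_n=\si.
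\]
Erasing the elements outside $S_i$ from the cycles of $\theta_i$ gives a
permutation $\phi_i$ of $S_i$. A cycle of $\theta_i$ which avoids $S_i$ is never
modified again, so it is a vertex.

\section{Maps as diagrams.}\label{sec:diagrams}

We first encode a pseudo map by the way in which the cycles of its motion
functions split and merge.

\begin{definition}
A \emph{diagram} of size $n$ and \emph{loss} $d\in\{1,2\}$ has \emph{nodes}
$1,\ldots,n$. A node is a \emph{split}, with one input and two outputs, or a
\emph{merge}, with two inputs and one output. The two slots of the same kind
are the \emph{branches}, numbered $1$ and $2$, and the third is the
\emph{trunk}. Each slot belongs to exactly one \emph{line}, of one of three
kinds:
\begin{itemize}
\item a \emph{face line} is a single input, and has a positive integer length;
\item a \emph{vertex line} is a single output, and has length $0$;
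\item an \emph{inner line} joins an output of a node to an input of a later
node, and has an integer length $\ell>0$ and a \emph{twist} $\tau\in[\ell]$.
\end{itemize}
At each node, the total length of the inputs exceeds that of the outputs by
$d$. The diagram is \emph{$\la$-marked} if it comes with a list of distinct
face lines of lengths $\la_1,\ldots,\la_k$, which are also given twists. The
loss is $2$ unless we say otherwise.
\end{definition}

Let $\phi$ be a labelled pseudo map. To define node $i$ of its diagram, put
$x=2i-1$ and $y=2i$. The passage from $\phi_{i-1}$ to $\phi_i$ has one of the
two forms
\begin{equation}\label{eq:step}
(x\,u\,y\,w)\ \longrightarrow\ (u),\,(w)
\qquad\text{or}\qquad
(x\,u),\,(y\,w)\ \longrightarrow\ (u\,w),
\end{equation}
where $u,w$ are possibly empty words. The node is a split in the first case and
a merge in the second. Its branches are numbered in the order written.

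Each output carries a linear word, namely $u$, $w$ or $uw$. Each input carries
a cyclic word with a \emph{distinguished letter}, which is $y$ for $(y\,w)$ and
$x$ otherwise. The cycles of $\phi_0$ are the face lines, and the empty outputs
are the vertex lines. A nonempty output stays unchanged until it becomes an
input of a later node. This gives an inner line, whose twist is the position of
the distinguished letter in the linear word. Lengths are numbers of letters.
The twist of a marked face is defined in the same way, by reading the face from
its marked half-edge.

\begin{prop}\label{prop:diagram}
This construction is a bijection from $\la$-marked labelled pseudo maps to
$\la$-marked diagrams of the same size, where $\la$ may be empty. Faces of
degree $\ell$ correspond to face lines of length $\ell$, vertices to vertex
lines, and components to components. A component of genus $g$ with $n$ edges
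has $n-1+g$ inner lines.
\end{prop}

\begin{proof}
Given a diagram, we recover the words by treating the nodes from $n$ down to
$1$. An output of node $i$ is either empty or an input of a later node. In the
second case its cyclic word is already known, and the twist tells where to cut
it. The inputs of node $i$ are then given by \eqref{eq:step}. For a merge, the
length of branch $1$ tells where $u$ ends. The face lines finally give the
cycles of $\phi$, and their twists give the marks. Each step is always possible
and inverts the corresponding step of the construction.

The claims on faces and vertices follow from Section~\ref{sec:defs}. A cycle of
$\theta_i$ lies in one component of $\phi$, so an inner line joins two edges of
the same component. Conversely, the reconstruction shows that each face uses
half-edges from a single component of the diagram. Hence the components agree.
If a component has $I$ inner lines, counting slots gives $3n=2I+f+v$, so that
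$I=n-1+g$.
\end{proof}

Order the inner lines by first node, then by last node, then by branch number
at the first node. Scan them in this order and keep each line which creates no
cycle with those already kept. We obtain the \emph{spanning forest} of the
diagram. The other inner lines are \emph{external}, and a component of genus
$g$ has $g$ of them.

\begin{lemma}\label{lem:join}
Let $Y$ be a set of face lines and vertex lines of a diagram. Consider the sets
$X$, made of $Y$ and of inner lines, which contain $0$ or $2$ lines at each
node. They exist if and only if each component contains an even number of lines
of $Y$. In that case, exactly one of them has any prescribed set of external
lines.
\end{lemma}

\begin{proof}
Fix the external lines of $X$ and remove the leaves of the spanning forest one
by one. The parity condition at a leaf decides whether its forest line is in
$X$. The condition at the last node of a component holds exactly when this
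component has an even number of lines of $Y$.
\end{proof}

We now characterize bicolored maps. Identify black with $0$ and white with $1$
in $\mathbb Z/2\mathbb Z$. A vector $\eps\in(\mathbb Z/2\mathbb Z)^n$ gives the
color $\eps_i$ to the half-edge $2i-1$ and the color $\eps_i+1$ to $2i$. The
\emph{defect} of an inner line from node $i$ to node $j$ is
\[
\tau+\beta+\eps_i+\eps_j \pmod 2,
\]
where $\tau$ is its twist and $\beta$ is the number of its ends which are
branches numbered $2$.

\begin{lemma}\label{lem:color}
The vector $\eps$ defines a proper coloring of the vertices if and only if all
lengths are even and all defects vanish. In that case, a vertex line which is
branch $k$ of node $i$ has color $\eps_i+k$.
\end{lemma}

\begin{proof}
Since $\al$ changes colors, $\si$ preserves them if and only if colors alternate
along every cycle of $\phi$. Inspect \eqref{eq:step}. The inputs of node $i$
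alternate if and only if the three lengths are even, the outputs alternate, and
each nonempty output starts with the correct color. This color is $\eps_i$ for
branch $2$ of a split, and $\eps_i+1$ otherwise. If the output enters node $j$,
its letter in position $\tau$ has color $\eps_j+1$ for branch $2$ of a merge,
and $\eps_j$ otherwise. So an alternating output starts with the correct color
exactly when its defect is zero. The first claim follows by increasing induction
on $i$ in one direction, and by decreasing induction in the other.

When lengths are even, a merge has a nonempty output. In a split, an empty word
$u$ is the vertex of $y$ and an empty word $w$ is the vertex of $x$. This gives
the second claim.
\end{proof}

In a bicolored pseudo map the parity of each twist is thus determined by $\eps$
and the branch numbers. This also holds for marked faces, since the marks are
black. Replacing each length $\ell$ by $\ell/2$ and each twist $\tau$ by
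$\lceil\tau/2\rceil$ gives the following.

\begin{cor}\label{cor:half}
Bicolored $\la$-marked labelled pseudo maps of size $n$ are in bijection with
pairs made of a $\la$-marked diagram of size $n$ and loss $1$, and a vector
$\eps\in(\mathbb Z/2\mathbb Z)^n$.
\end{cor}

\section{The bijections.}\label{sec:bij}

Both bijections flag some lines of a diagram, separate the flagged lines from
the others, and rewire them. We describe these common steps first. The
statements of this section are proved in Section~\ref{sec:proofs}.

\titre{Step 1: Unfolding.} Consider a $\la$-marked diagram with a set of
\emph{flagged} lines, such that each node meets $0$ or $2$ of them. A node which
meets two is \emph{flagged}, and its two flagged slots are its \emph{ports}. We
number the ports $1$ and $2$: a flagged branch keeps its number, and a flagged
trunk takes the remaining one. We speak of a \emph{flagged diagram} if the
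flagged face lines are exactly the marked ones, and every flagged vertex line
is at a port numbered $1$.

The \emph{skeleton} is obtained by erasing the flagged lines. At a flagged node
it retains only the number of the node and its unflagged line, as an input or
an output. It forgets the type of that node and its branch numbers. The
\emph{charge} of a flagged node is $\ell-d$ if its unflagged line is an input of
length $\ell$, and $-\ell-d$ if it is an output of length $\ell$. The charges,
read in order, form the \emph{charge word} of the skeleton.

\begin{definition}
Let $\ka=(\ka_1,\ldots,\ka_r)$ be a word of integers. A \emph{wiring} of type
$(\la,\ka)$ has $k$ \emph{sources} followed by $r$ \emph{nodes}. Source $j$ has
one port, of \emph{value} $\la_j$. Node $i$ has two ports, numbered $1$ and $2$,
whose integer values add up to $\ka_i$. A port of value $0$ is \emph{dead}, and
must be numbered $1$. The other ports are perfectly matched by \emph{wires}. A
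wire of length $\ell>0$ joins a port of value $\ell$ to a port of value $-\ell$
of a later node, and has a twist in $[\ell]$.
\end{definition}

The connected components of a wiring are its \emph{strands}. A strand is a
cycle, or a path whose ends are sources or dead ports. The flagged lines of a
flagged diagram form a wiring. Its sources are the marked faces, and a flagged
output or input of length $\ell$ has value $\ell$ or $-\ell$ respectively.

\begin{prop}\label{prop:unfold}
Fix a skeleton with charge word $\ka$, and any list $\la$. Taking the wiring is
a bijection from the $\la$-marked flagged diagrams with this skeleton to the
wirings of type $(\la,\ka)$.
\end{prop}

\titre{Step 2: Rewiring.} Suppose that all letters of $\ka$ are even. Then the
wires of a strand have lengths of the same parity. A wiring with no source and
a single strand is therefore a cycle with odd lengths, a cycle with even
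lengths, or a \emph{segment}, that is, a path with two dead ends and even
lengths. We denote these three sets by $\Odd(\ka)$, $\Even(\ka)$ and
$\Seg(\ka)$. For an arbitrary word $\ka$, let $\Paths_\la(\ka)$ be the set of
wirings of type $(\la,\ka)$ with no cycle and no dead port.

\begin{prop}\label{prop:rewire}
The procedure below defines bijections
\begin{align}
\Odd(\ka)&\longrightarrow\Even(\ka)\uplus\Seg(\ka)
\qquad\text{(all $\ka_i$ even)},\tag{A}\\
4\,\Paths_{1,3}(\ka)&\longrightarrow
3\,\Paths_{2,2}(\ka)\uplus2\,\Paths_{1,1,1,1}(\ka).\tag{B}
\end{align}
They and their inverses use $O(r^3)$ moves, where $r$ is the length of $\ka$.
\end{prop}

To make a \emph{move}, take the least $i$ such that $\ka_i\geq0>\ka_{i+1}$, and
put $m=\ka_i-\ka_{i+1}$. There are three cases.
\begin{enumerate}
\item If no wire joins the nodes $i$ and $i+1$, exchange these two nodes.
\item If they are joined by a wire of twist $\tau>m$, subtract $m$ from its
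length and from its twist.
\item If they are joined by a wire of twist $\tau\leq m$, contract it. Let $e$
and $e'$ be the other ports of the nodes $i$ and $i+1$ respectively. They become
the ports of a single node. One of them keeps its number: the dead one if there
is one, and $e$ otherwise. The other takes the remaining number, and we call
$\pi$ its former number. Put $s=\tau$ if $e$ is now port $1$, and $s=m+1-\tau$
otherwise.
\end{enumerate}
In cases (1) and (2) the letters $\ka_i$ and $\ka_{i+1}$ are exchanged, and we
record the symbol \emph{swap}. In case (3) they are replaced by their sum, and
we record $(s,\pi)\in[m]\times[2]$.

The procedure makes moves until there is no such index $i$ or, for (A), until
two nodes are left. It then replaces the wiring according to the following
rules. Finally it undoes the recorded moves on the new wiring, in reverse order.

\emph{Rule for} (A). The final word is $(a,-a)$, with $a>0$ even. A segment is
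determined by a twist in $[a]$. A cycle is encoded by $(j,\ell,k,\pi)$, with
$1\leq j\leq\ell<k\leq a$ and $\pi\in[2]$. Here the wire leaving port $1$ has
length $\ell$ and twist $j$ and arrives at port $\pi$, while the other wire has
twist $k-\ell$. For odd $\ell$ we set
\[
(j,\ell,k,\pi)\longmapsto
\begin{cases}
(j+1,\ \ell+1,\ k+1,\ \pi)&\text{if }k<a,\\
(1,\ a-\ell+1,\ a-\ell+1+j,\ \pi)&\text{if }k=a,\ j<\ell,\\
\text{the segment of twist }\ell+\pi-1&\text{if }k=a,\ j=\ell.
\end{cases}
\]

\emph{Rule for} (B). The final word has negative letters, of sum $-4$. The
\emph{opening} of the wiring consists of the port values of the first node and
of the wires entering it, with their twists. It leaves some positive ports
unused, among the sources and at the first node. We sort them by value, then by
position, and view them as the sources of a wiring on the later nodes. The
numbers of openings are as follows.
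\begin{equation}\label{eq:table}
\begin{array}{c|ccc|c}
\ka_1&\la=(1,3)&\la=(2,2)&\la=(1,1,1,1)&\text{unused values}\\ \hline
-1&6&8&0&(1,2)\\
-2&6&0&12&(1,1)\\
-3&0&0&0&\\
-4&6&8&0&\text{none}
\end{array}
\end{equation}
In each nonzero row, each side of (B) has $24$ pairs made of a copy number and
an opening. We fix once and for all a bijection between these two sets of $24$
pairs. The rule applies it and keeps the wiring on the later nodes.

\titre{The bijection $\Phi$.} Take the diagram of a labelled even map, and flag
its lines of odd length. They form disjoint cycles, and all charges are even.
Apply (A) to each cycle, keeping its set of nodes and the skeleton. This gives a
connected flagged diagram with even lengths and, say, $h$ external lines. We
turn it into a decorated map as follows.
\begin{itemize}
\item Let $\eps$ be the unique vector with $\eps_n=0$ for which the lines of the
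spanning tree have defect zero.
\item For each external line in order, write down its defect and whether it is
flagged. This gives $b\in\{0,1\}^{2h}$.
\item Exchange the two branch numbers at each node $i$ which has a flagged
vertex line and satisfies $\eps_i=1$.
\item On each line whose defect is now nonzero, change the parity of the twist
$\tau$ while keeping $\lceil\tau/2\rceil$.
\end{itemize}
Let $B$ be the map with the resulting diagram, and let $T$ be its set of flagged
vertices. The image of the even map under $\Phi$ is $(B,T,b)$.

\begin{thm}\label{thm:Phi}
The mapping $\Phi$ is a bijection from labelled even maps of genus $g$ to
labelled decorated maps of total genus $g$. It preserves the multiset of face
degrees and sends a bipartite map $B$ to $(B,\emptyset,0)$. The root-edge of a
map is a loop if and only if the root-vertex of its image is in $T$.
\end{thm}

For instance, $\phi=(1,3,2,4)$ is the torus made of one square. Its diagram is a
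split followed by a merge, joined by two lines of length $1$. This is the cycle
$(1,1,2,1)$ for the word $(2,-2)$, and it becomes the segment of twist $1$. The
map $B$ has face $(1,2,3,4)$. It is the path with two edges, and $T$ consists of
its two ends.

\titre{The bijection $\Theta$.} Take a map in $\cM_g(1,3)$, a copy number in
$[4]$, and $g$ bits. By Lemma~\ref{lem:join}, the bits determine a set of flagged
lines containing the two marked faces and no vertex line. Apply (B) to the strand
joining the two sources, keeping the other strands and the skeleton. Then read
off a marked pseudo map and new bits, again by Lemma~\ref{lem:join}.

\begin{thm}\label{thm:Theta}
The mapping $\Theta$ is a bijection
\[
2^g\big(4\,\cM_g(1,3)\big)\longrightarrow
2^g\big(3\,\cM_g(2,2)\uplus\cM_{g-1}(1,1,1,1)\uplus6\,\cS_g\big).
\]
It preserves the size, the number of vertices, and the multiset of degrees of
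the unmarked faces. The same holds in the bicolored version.
\end{thm}

By Proposition~\ref{prop:rewire}, the mappings $\Phi$, $\Theta$ and their
inverses are computable in time polynomial in the size, uniformly in the genus.

\section{Enumerative corollaries}\label{sec:enum}

Dividing by the number of relabellings in Theorems~\ref{thm:Phi} and
\ref{thm:Theta}, and by $2^g$ in the latter, gives our first formulas.

\begin{cor}
Equations \eqref{eq:JV}, \eqref{eq:LC} and \eqref{eq:KP} hold, and so does the
bicolored version of \eqref{eq:KP}.
\end{cor}

For quadrangulations, Tutte's construction identifies $B$ with a general rooted
map whose vertices are the white vertices of $B$. As an example, the rooted maps
with two edges are one toroidal map, and $2$, $5$, $2$ planar maps with $1$, $2$,
$3$ vertices. Hence there are $4+5+2\cdot3=15$ rooted quadrangulations of the
torus with two faces. In $4+2=6$ of them the root-edge is not a loop.

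\begin{cor}
The recurrences \eqref{eq:GJ} and \eqref{eq:CC} hold.
\end{cor}

\begin{proof}
We remove the marked faces by local operations, as in \cite{GJ,CC}.

Let $N_g(\la;e)$ count the unlabelled $\la$-marked maps of genus $g$ with $e$
edges whose unmarked faces are triangles. In the dual map, the marks are at
vertices of degrees $\la_j$ and the other vertices are trivalent. Given a
half-edge, we may subdivide its edge by a marked vertex of degree $2$. We may
also subdivide it and attach a marked leaf on its right. These operations are
reversible, and they produce all maps whose last mark has degree $2$ or $1$ in
the families below, with three exceptions. Two of them are the loop and the loop
with a pendant leaf, which are counted by $t_0(0)=1$. The third is the edge
joining two leaves, so that $N_0(1,1;1)=1$. For $n\geq0$ we get
\begin{gather*}
N_g(1;3n+2)=N_g(2;3n+1)=t_g(n),\\
N_g(2,2;3n+2)=(6n+2)t_g(n),\qquad N_g(1,1;3n+4)=(6n+4)t_g(n),\\
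N_g(1,1,1,1;3n+2)=6n(6n-4)N_g(1,1;3n-2).
\end{gather*}
Marking a half-edge at a trivalent vertex gives $N_g(1,3;3n+2)=(6n+3)t_g(n)$.
For $n\geq1$, the terms with $3n+2$ edges in \eqref{eq:KP} therefore read
\[
6(4n+2)\,t_g(n)=6(3n+1)\,t_g(n)+6R,
\]
where $R$ is the right-hand side of \eqref{eq:GJ}. This proves \eqref{eq:GJ}.

Now let $N'_g(\la;e)$ be the bicolored analogue, with unmarked faces of degree
$4$. By Tutte's construction, $q_g(n)$ counts bicolored quadrangulations with
$2n$ edges and a distinguished edge. Opening an edge into a marked face of degree
$2$ gives
\[
N'_g(1;2n+1)=q_g(n),\qquad
N'_g(\la,1;e+1)=e\,N'_g(\la;e)\quad(\la\text{ nonempty}).
\]
Marking a second face gives $N'_g(2,2;2n)=2(n-1)q_g(n)$. Deleting the
distinguished edge either merges two faces into a hexagon, or removes a black or
white leaf and leaves a face of degree $2$. Hence
$q_g(n)=N'_g(3;2n-1)+2q_g(n-1)$. Take the terms with $2n$ edges in the bicolored
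version of \eqref{eq:KP}, and add $8(2n-1)q_g(n-1)$ to both sides. We obtain
\[
4(2n-1)\,q_g(n)=6(n-1)\,q_g(n)+2R',
\]
where $R'$ is the right-hand side of \eqref{eq:CC}. This proves \eqref{eq:CC}.
\end{proof}

\section{Proofs and inverse bijections.}\label{sec:proofs}

\subsection{Proofs concerning the unfolding.}

\begin{proof}[Proof of Proposition~\ref{prop:unfold}]
The condition on lengths at a flagged node says exactly that its two port values
add up to its charge. So the flagged lines form a wiring of type $(\la,\ka)$.

Conversely, attach any wiring of this type to the flagged nodes of the skeleton.
Negative ports become inputs, positive ports become outputs, and dead ports
become vertex lines. Wires from the sources become marked face lines. The
condition on lengths holds at each node. The three slots of a node are not all
outputs, because $d>0$. They are not all inputs, because their total length
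would then be at least $3>d$. Hence the node is a split or a merge, and its type
is determined. At least one of its branches is flagged, so exactly one numbering
of the branches gives the required port numbers.
\end{proof}

\subsection{Proofs concerning the rewiring.}

\begin{lemma}\label{lem:move}
Let $\ka$ be a word to which the procedure applies a move, at index $i$. Let
$\ka'$ be obtained by exchanging $\ka_i$ and $\ka_{i+1}$, and $\ka''$ by adding
them. If $W$ is any of the families $\Odd$, $\Even$, $\Seg$, $\Paths_\la$, then
the move and its record define a bijection
\[
W(\ka)\longrightarrow W(\ka')\ \uplus\ [m]\times[2]\times W(\ka'').
\]
\end{lemma}

\begin{proof}
Write $\ka_i=b$ and $\ka_{i+1}=-a$, so that $m=a+b>0$. Suppose that the two nodes
are joined by two wires, or by one wire with both other ports dead. Then they
form a whole strand without sources. This is impossible in $\Paths_\la$. It is
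also impossible in the other families, where the only strand has at least three
nodes. So the move is defined.

In case (2), the length of the wire is at least $\tau>m$, so it stays positive.
The two charges become $b-m=-a$ and $-a+m=b$. In a wiring with word $\ka'$, node
$i$ has negative charge, hence at most one outgoing wire. If it is not joined to
node $i+1$, the wiring has a unique preimage, in case (1). Otherwise it has a
unique preimage in case (2), obtained by adding $m$ to the length and to the
twist of the joining wire.

In case (3), the wires at $e$ and $e'$ do not end at the nodes $i$ and $i+1$
again. So the contraction respects the order of the nodes and gives a wiring with
word $\ka''$. Conversely, take such a wiring and a pair $(s,\pi)$. Let $z_1,z_2$
be the port values at node $i$, and put $p=b-z_1$. Since $z_1+z_2=b-a$, we have
$b-z_2=m-p$. There are two ways to expand the node.
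\begin{itemize}
\item If $e$ is port $1$, the new wire has length $p$ and twist $s$. This is
allowed exactly when $s\leq p$.
\item If $e$ is port $2$, the new wire has length $m-p$ and twist $m+1-s$. This
is allowed exactly when $s>p$.
\end{itemize}
Exactly one of the two is allowed, and its twist is in $[m]$. We now know which
port is $e$, hence which port kept its number. The former number of the other
port is $\pi$. In particular a dead port is again numbered $1$. So the preimage
exists and is unique.

The moves and their inverses preserve the number of strands, their nature as
cycles or paths, and the ends of the paths. When the charges are even, they also
preserve the parity of the lengths along each strand. Thus they respect the
family $W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rewire}]
A swap decreases the number of pairs $i<j$ with $\ka_i\geq0>\ka_j$, and a
contraction shortens the word. So the procedure stops after $O(r^3)$ moves.

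The index of a move, the set of its possible records and the stopping condition
depend only on the current word. The next word depends only on the current word
and on the record. Iterating Lemma~\ref{lem:move} therefore gives a bijection
\[
W(\ka)\longrightarrow\biguplus_{\rho}W(\ka^\rho),
\]
where $\rho$ runs over the complete sequences of records and $\ka^\rho$ is the
final word. The sequences $\rho$ and the words $\ka^\rho$ are the same for the
three families in (A), and the same for the three families in (B). It remains to
check that the two rules are bijections for each final word.

For (A), the first node of a wiring has no negative port, and the last node has
no positive port. So the first charge is positive and the last is negative. Hence
the three sets are empty unless the final word is $(a,-a)$ with $a>0$. The first
line of the rule is a bijection onto the even cycles with first coordinate at
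least $2$. In the second line, $\ell'=a-\ell+1$ runs over the even numbers from
$2$ to $a-2$, and $j$ runs over $[a-\ell']$. This gives each even cycle with
first coordinate $1$ once. The third line gives each twist in $[a]$ once.

For (B), the last charge of a wiring is negative. Since no move applies, all the
charges are negative. Their sum is $-4$, because the values of all the ports add
up to zero. The first node is joined to a source, so it lies on no cycle. A
wiring is thus an opening together with an arbitrary element of
$\Paths_{\la'}(\ka^\rho_2,\ka^\rho_3,\ldots)$, where $\la'$ lists the unused
values.

Let the first charge be $-k$. The first node may absorb one source of value
$\ell>k$ and emit a wire of length $\ell-k$. This happens in $2\ell$ ways for
each such source, according to the port and the twist. It may instead absorb two
sources of values $\ell+\ell'=k$, in $2\ell\ell'$ ways for each such unordered
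pair. These counts give \eqref{eq:table}, and $4\cdot6=3\cdot8=2\cdot12$.
\end{proof}

\subsection{Proofs of the two theorems.}

\begin{proof}[Proof of Theorem~\ref{thm:Phi}]
In a diagram of loss $2$, each node meets an even number of lines of odd length.
For an even map these lines are all inner. So Proposition~\ref{prop:diagram}
identifies labelled even maps with the connected unmarked flagged diagrams whose
skeleton has even lengths and whose strands are odd cycles.

Replacing a strand by another strand on the same nodes does not affect
connectedness. By Propositions~\ref{prop:unfold} and \ref{prop:rewire}, applying
(A) to each strand is therefore a bijection onto the set $\mathcal D$ of
connected unmarked flagged diagrams with even lengths. The face lines and the
unflagged vertex lines belong to the skeleton, so they are preserved.

Now take a diagram in $\mathcal D$. Each flagged vertex line is an output of a
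split, and it is branch $1$ since it is port $1$. After the exchanges, such a
line at node $i$ is branch $1$ if $\eps_i=0$ and branch $2$ if $\eps_i=1$. The
last operation cancels all defects. By Lemma~\ref{lem:color}, the vector $\eps$
is a proper coloring of $B$ in which all vertices of $T$ are white. The root is
white because $\eps_n=0$, and $|T|$ is twice the number of segments. So $(B,T,b)$
is a decorated map. The exchanges do not alter the order of the inner lines,
because a node with a vertex line has at most one inner output. Hence they do not
alter the spanning tree.

Conversely, let $(B,T,b)$ be a labelled decorated map. Its coloring gives $\eps$,
with $\eps_n=0$. By Lemma~\ref{lem:color}, a vertex of $T$ at node $i$ is branch
$1$ if $\eps_i=0$ and branch $2$ if $\eps_i=1$. Exchange the branches in the
second case. Next choose the parities of the twists, keeping
$\lceil\tau/2\rceil$, so that the defects vanish on the spanning tree and agree
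with $b$ on the external lines. Finally flag the unique set of lines given by
Lemma~\ref{lem:join} for $Y=T$ and the remaining bits of $b$. The result is in
$\mathcal D$, and the two constructions are inverse to each other.

The even map has the same numbers of edges and faces as $B$, and $|T|$ fewer
vertices. Euler's formula gives $g=h+|T|/2$. If it is bipartite, then no line is
flagged and all defects vanish, by Lemma~\ref{lem:color}. So it is left
unchanged, with $T=\emptyset$ and $b=0$.

The outputs of node $n$ are vertex lines. So this node is either a split with an
input of length $2$, or a merge with two inputs of length $1$. The root-edge has
two distinct ends in the first case, and is a loop in the second. Thus node $n$
is flagged if and only if the root-edge is a loop. After rewiring, node $n$ is a
split with two vertex lines. It is flagged if and only if its branch $1$ is
flagged. This branch is the vertex of the half-edge $2n$, and it is not exchanged
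since $\eps_n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Theta}]
Let $\cF(\la)$ be the set of $\la$-marked flagged diagrams with no flagged vertex
line, in which every component contains a marked face. By
Proposition~\ref{prop:unfold}, such a diagram is given by four pieces of data: the
skeleton, the set $A$ of nodes on the strands which contain sources, the cycles on
the other flagged nodes, and an element of $\Paths_\la(\ka)$, where $\ka$ lists
the charges of $A$. The condition on components says that every node is connected
to $A$ by the skeleton and the cycles. It does not involve the fourth piece.
Hence (B) gives a bijection
\[
4\,\cF(1,3)\longrightarrow3\,\cF(2,2)\uplus2\,\cF(1,1,1,1)
\]
which preserves the skeleton. In particular it preserves the size $n$, the number
$v$ of vertices, and the unmarked face lines, say $f$ in number. Restrict it to
the diagrams with $v-n+f=-2g$.

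By Lemma~\ref{lem:join}, each component contains an even number of marked faces.
With two marks, the pseudo map is therefore connected and of genus $g$, and it
can be flagged in $2^g$ ways. With four marks there are two cases. If the pseudo
map is connected, it has genus $g-1$ and can be flagged in $2^{g-1}$ ways, so it
appears $2^g$ times in $2\,\cF(1,1,1,1)$. Otherwise it has two components whose
genera add up to $g$, and it can be flagged in $2^g$ ways. There are three ways to
pair the marks, so this case gives $6\cdot2^g$ copies of $\cS_g$.

For the bicolored version, apply the same argument to diagrams of loss $1$, using
Corollary~\ref{cor:half} and leaving $\eps$ unchanged.
\end{proof}

\section{Rooted maps, and link with the Virasoro algebra.}\label{sec:rooted}

\subsection{Removing the labels.}
If a rooted map is given a uniformly random labelling before $\Phi$ is applied,
we obtain a fractional bijection in the sense of \cite{CFF}. It turns a uniform
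rooted even map with given genus and face degrees into a uniform rooted decorated
map, in polynomial time. For a deterministic bijection we recall two constructions
on finite sets; see \cite{FP}.

\emph{Subtraction.} Let $F:X\uplus Z\to Y\uplus Z'$ and $G:Z\to Z'$ be
bijections. Send $x\in X$ to the first term of $F(x),FG^{-1}F(x),\ldots$ which
lies in $Y$. This is a bijection from $X$ to $Y$, since the graph formed by $F$
and $G^{-1}$ is a disjoint union of cycles and of paths from $X$ to $Y$.

\emph{Division.} Let $F:X\times C\to Y\times C$ be a bijection, and fix $c\in C$.
Let $f(x)$ and $f'(y)$ be the first coordinates of $F(x,c)$ and $F^{-1}(y,c)$.
Then $f$ is a bijection from the set $X_0$ of periodic points of $f'f$ to the set
$Y_0$ of periodic points of $ff'$. These sets are nonempty if $X$ is. Match them
by $f$, subtract $X_0\times C$ and $Y_0\times C$, and repeat. This ends with a
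bijection from $X$ to $Y$.

\begin{cor}
The statement of Theorem~\ref{thm:Phi} holds for rooted maps, for a bijection
obtained from $\Phi$ by division.
\end{cor}

\begin{proof}
Represent each rooted map by its lexicographically least labelling. This
identifies labelled maps with pairs made of a rooted map and an element of the
group $C$ of relabellings fixing the root. The same holds for decorated maps,
where $C$ acts on $B$ and $T$ and fixes $b$. Divide by $C$, with $c$ the identity,
separately for each genus, each multiset of face degrees and each type of
root-edge. A bipartite map $B$ is matched with $(B,\emptyset,0)$ in the first
round.
\end{proof}

In the same way, division turns $\Theta$ into a bijection for \eqref{eq:KP}
between unlabelled objects. The operations of Section~\ref{sec:enum}, one
subtraction and one more division then give bijections between rooted objects for
\eqref{eq:GJ} and \eqref{eq:CC} exactly as they are written.

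\subsection{The algebra behind the moves.}
The proofs above use no algebra, but they were suggested by classical facts.
Represent an open wire of length $\ell$ by a variable $p_\ell$, which is absorbed
by $\ell\,\partial/\partial p_\ell$. Up to normalization, a node of charge $-k$ is
then the generator $L_k$ of an oscillator representation of the Virasoro algebra
\cite{KR}. Lemma~\ref{lem:move} is the relation
\[
L_aL_{-b}=L_{-b}L_a+(a+b)L_{a-b},
\]
and the central term, which appears when $a=b$, counts the strands with two nodes.

Bijection (A) reflects the fact that the representation of central charge $1$ and
weight $1/16$ arises both from a twisted boson and from an untwisted one
\cite{Zam}. Table \eqref{eq:table} says that $4p_1p_3-3p_2^2-2p_1^4$ is a singular
vector. The link between singular vectors and the bilinear equations of the KP
hierarchies is studied in \cite{WY}. What makes these facts usable for a bijection
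is that the relation is only needed for $a>0$ and $b\geq0$, where all its terms are
nonnegative.

\end{document}
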